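\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\Sig}{\Sigma}
\newcommand{\sig}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gl}{gl}
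\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\HS}{HS}

\begin{document}
\title[Quantum Liouville measures and modular functors]
{Quantum Liouville measures and unitary modular functors
for complex simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simply connected compact simple group $K$ and every real $q>1$ we
construct a quantum analog of the Liouville measure on the moduli space of flat
$K$-connections on a surface of negative Euler characteristic, closed surfaces
included, and prove that it is positive. The associated Hilbert spaces are part
of a unitary modular functor whose labels are unitary representations of the
complex quantum group $G_q$. Mapping class groups act unitarily, and cutting a
surface along a curve decomposes its Hilbert space into a direct integral over
the principal series with respect to the Plancherel measure. This is the
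structure expected of Chern--Simons theory with complex gauge group at level
zero. As an application we find the joint spectrum of the Wilson loops along a
pants decomposition.
\end{abstract}
\maketitle

\section{Introduction}

Fix a simply connected compact simple Lie group $K$ with maximal torus $T$ and
complexification $G$, and a real number $q>1$. Reshetikhin and Yakimov \cite{RY}
wrote the Haar integral on the quantized function algebra $\Cset_q[K]$ as an
integral over $T$ of weighted traces, one for each symplectic leaf of maximal
dimension. They also extended quantum traces to infinite dimensional
representations and used them to define quantum $c$-functions for $G$. Harmonic
analysis on the complex quantum group $G_q$, the Drinfeld double of the quantized
group $K$, has since been developed as far as the Plancherel formula
\cite{VY1,VY2}; see \cite{FY} for an introduction.

At a root of unity, quantum traces lead to a modular functor \cite{RT}. It
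assigns finite dimensional representations of mapping class groups to surfaces,
and these decompose into finite direct sums when a surface is cut. For real $q$
the expected counterpart is Witten's Chern--Simons theory with gauge group $G$
\cite{W1} at level zero, see \cite{BNR,GT}. Its state spaces should be Hilbert
spaces quantizing the moduli spaces of flat $G$-connections, and the direct sums
should become direct integrals. In this paper we construct such a modular functor
for every $G$.

Our starting point is the problem of \cite{RY} with $K$ replaced by the moduli
space of flat $K$-connections on a surface $\Sig$. The regular functions on this
space are quantized by the skein algebra $\Sk(\Sig)$, which is spanned by ribbon
graphs in $\Sig\times[0,1]$ colored by finite dimensional $U_q\g$-modules. If
$\Sig$ has boundary, the Haar integral gives a functional $H$ on $\Sk(\Sig)$. If
$\Sig$ is closed, its moduli space is a singular symplectic leaf in that of
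$\Sig$ minus a disc. Witten's formula \cite{W2} for the Liouville measure of this
leaf suggests the functional
\begin{equation}\label{i1}
H_\Sig(a)=\sum_V d_V\,H(\partial_V\, a).
\end{equation}
Here $V$ runs through the simple modules, $d_V$ is the quantum dimension, and
$\partial_V$ is the loop around the disc colored by $V$. We prove that in genus
at least two the series converges to a trace on $\Sk(\Sig)$, and that
\begin{equation}\label{i2}
H_\Sig(a\,a^\vee)\ge 0,\qquad a\in\Sk(\Sig),
\end{equation}
where $a\mapsto a^\vee$ is the conjugate linear automorphism which reverses
links. Thus $\Sk(\Sig)$ completes to a Hilbert space. Left and right
multiplications are adjoint to each other in it, as one expects of quantized
holomorphic and antiholomorphic functions.

These spaces belong to a larger family, which is the subject of our main result,
Theorem~\ref{tmain}. To a surface of negative Euler characteristic whose boundary
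circles are labelled by unitary principal series representations
$\sig=(\sig_1,\dots,\sig_n)$ of $G_q$, $n\ge0$, we attach a Hilbert space
$\HH(\Sig;\sig)$ with a unitary action of the mapping class group. Further holes
may be made in $\Sig$ and labelled by arbitrary unitary representations. If
$\Sig_\ga$ is obtained by cutting along a curve $\ga$ which splits off no disc or
annulus, there is a canonical unitary
\begin{equation}\label{i3}
\HH(\Sig;\sig)\cong\int^\oplus \HH(\Sig_\ga;\sig,\pi,\bar\pi)\,d\pi ,
\end{equation}
where $d\pi$ is the Plancherel measure of $G_q$. It diagonalizes the Dehn twist
and the Wilson loops along $\ga$. This is proved in Section~\ref{smain}. In
Section~\ref{strace} we deduce \eqref{i2} and show that $H_\Sig$ tends to the
Liouville measure as $q\to1$.

The inequality \eqref{i2} is not formal. When there are finitely many simple
objects, $\sum d_V\partial_V$ is a positive multiple of a projection. Here it is
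the analog of integration over a nonamenable group: $d_V$ is the value of the
character of $V$ at $q^{2\rho}$, while the joint spectrum of the $\partial_V$ lies
in $T/W$. Our argument rests on two facts. The matrix coefficients of the action
of $G_q$ at the boundary of a surface are $O(d_V^{\,\chi(\Sig)})$, and the small
circle in \eqref{i1} can be exchanged for any other simple closed curve. Along a
nonseparating curve only tempered representations occur, and there positivity
follows from the Plancherel formula. This last step is modelled on the treatment
of integrals of tempered matrix coefficients in \cite[Section 6.2]{SV}.

Section~\ref{sfusion} contains an application. Using the quantum dressing action
discussed in \cite[Section 6.1]{RY}, we find which labels occur when \eqref{i3}
is iterated along a pants decomposition. Up to a null set, the only constraint
comes from the center of $G$.

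Most earlier work concerns $G=SL_2$. In that case Bullock, Frohman and
Kania-Bartoszy\'nska \cite{BFK} introduced \eqref{i1} and proved that it is a
convergent trace. Buffenoir, Noui and Roche \cite{BNR} built unitary
representations of the algebra of observables from the principal series.
Costantino and Martelli \cite{CM} constructed unitary representations of mapping
class groups of punctured surfaces, which correspond to the spaces of our
Section~\ref{shaar}. Gaiotto and Teschner \cite{GT} predicted \eqref{i2} from the
unitarity of four dimensional supersymmetric field theories, proposed to quantize
complex Chern--Simons theory by means of it, and developed the case of $SL_2$. As
far as we know, neither \eqref{i2} nor \eqref{i3} has been proved in higher rank.
For other levels and for split real groups see \cite{AK,D,T,FG}. Our skein
theoretic framework is that of Walker \cite{Wa} and Kirillov \cite{Ki}. For
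finitely many simple objects the inner products and the gluing formula of
Section~\ref{shaar} are familiar from their approach to Turaev--Viro theory.

We treat level zero only, and we do not construct invariants of closed
$3$-manifolds. Also, positivity means semidefiniteness throughout, and null
vectors are divided out. For $SL_2$ and closed surfaces we show that there are
none. In higher rank we leave this question open.

Section~\ref{sprel} collects the known facts that we use.
Section~\ref{shaar} contains the gluing formula and the estimate on which the
rest depends.

\section{Preliminaries on quantum groups and string nets}\label{sprel}

\subsection{The category $\CC$}
Let $\g$ be the Lie algebra of $G$. We write $P$ and $Q$ for the weight and root
lattices, $Q_+$ for the positive cone in $Q$, $\Delta_+$ for the positive roots,
$\rho$ for their half sum and $W$ for the Weyl group. The value of $\la\in P$ at
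a point $t$ of the complex torus $T_\Cset$ is $t^\la$. For $\mu\in P$ define
$q^\mu\in T_\Cset$ by $(q^\mu)^\la=q^{(\mu,\la)}$. As in \cite{RY}, the Hopf
$*$-algebra $U_q\g$ has generators $X_i^\pm$ and $K_i=q^{\alpha_i}$ with
\[
\Delta(X_i^+)=X_i^+\ot K_i+1\ot X_i^+,\qquad
\Delta(X_i^-)=X_i^-\ot 1+K_i^{-1}\ot X_i^- ,
\]
and $S^2(x)=q^{2\rho}xq^{-2\rho}$. The $X_i^\pm$ generate subalgebras $U^\pm$.

Let $\CC$ be the category of finite dimensional $*$-representations of type~1,
and $\Irr$ the set of its simple objects $L(\la)$. It is a rigid $C^*$-tensor
category \cite{NT}. We denote duals by $\bar X$ and always use the standard
duality morphisms, called cups and caps. They define the quantum trace $\Tr$ and
the quantum dimension $d_X=\Tr 1_X$. Cups and caps have norm $d_X^{1/2}$, and
bending a leg of a morphism $f$ does not change $\Tr(f^*f)$. Write $\ch_V$ for
the character of $V$. For $V=L(\la)$ we have
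$d_V=\ch_V(q^{2\rho})\ge\max(\dim V,q^{2(\la,\rho)})$, and hence
\begin{equation}\label{zeta}
\sum_{V\in\Irr}(\dim V)^n\,d_V^{-1}<\infty\qquad\text{for all }n .
\end{equation}

The $R$-matrix makes $\CC$ a ribbon category with positive twists $\theta_V$.
Since $q$ is real, the braiding satisfies
\begin{equation}\label{cstar}
c_{X,Y}^*=c_{Y,X}.
\end{equation}
For vectors $\xi,\eta$ of weights $\nu,\mu$, the vector $c(\xi\ot\eta)$ equals
$q^{(\mu,\nu)}\eta\ot\xi$ plus terms in which the weight of $\xi$ has been raised.

\begin{lemma}\label{lmult}
Let $X,Y\in\CC$ and $V,V'\in\Irr$.

(i) The sum over $V'$ of the dimensions of the spaces $\Hom(V\ot X,Y\ot V')$ is
at most $\dim X\dim Y$. If such a space is nonzero, then $d_{V'}/d_V$ and
$\dim V'/\dim V$ lie between positive bounds depending only on $X$ and $Y$.

(ii) Every $\phi\colon V\ot X\to Y\ot V'$ satisfies
$\|\phi\|^2\le d_Xd_V^{-1}\Tr(\phi^*\phi)$.
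\end{lemma}

\begin{proof}
Put $Z=\bar Y\ot X$. The multiplicity of $L(\la')$ in $L(\la)\ot Z$ is at most
$\dim Z_{\la'-\la}$. If it is nonzero, then $V'\subset V\ot Z$ and
$V\subset V'\ot\bar Z$. This gives (i). A simple summand $N$ of $V\ot X$
satisfies $V\subset N\ot\bar X$. So every nonzero spectral projection of
$\phi^*\phi$ has trace at least $d_V/d_X$, which gives (ii).
\end{proof}

\subsection{String nets}
Surfaces are compact and oriented, with parametrized boundary circles. A surface
is \emph{bordered} if none of its components is closed. A boundary condition $X$
is a finite set of points of $\partial\Sig$ colored by objects of $\CC$. A
\emph{net} is a graph embedded in $\Sig$ and ending at these points, with edges
colored by objects and vertices by morphisms. The space $A(\Sig;X)$ is the span
of all nets modulo the relations of the graphical calculus of $\CC$ inside
embedded discs. Orientation preserving diffeomorphisms act on these spaces, and
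those isotopic to the identity relative to the boundary act trivially.

We need two standard facts \cite{Wa,Ki,FSY}. For a disc $D$,
\begin{equation}\label{disc}
A(D;X_1,\dots,X_k)=\Hom(\one,X_1\ot\dots\ot X_k).
\end{equation}
If $\Sig_\beta$ is obtained by cutting along a properly embedded arc $\beta$
which avoids the marked points, then gluing is an isomorphism
\begin{equation}\label{arc}
\bigoplus_{V\in\Irr}A(\Sig_\beta;X,V,\bar V)\cong A(\Sig;X).
\end{equation}
The second fact is the excision theorem, which holds for any pivotal category,
combined with the semisimplicity of $\CC$.

\subsection{The tube category}
The objects of the tube category $\TT$ are the boundary conditions on $S^1$. Its
morphisms, or tubes, are
\[
\TT(X,Y)=A(S^1\times[0,1];\bar X,Y),
\]
and they act on $A(\Sig;\,\cdot\,)$ at each boundary circle. Reflecting the
annulus in its middle circle and taking adjoints gives $x^*\in\TT(Y,X)$. Turning
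the annulus over, preserving orientation, gives $x^\circ\in\TT(\bar Y,\bar X)$.
We put $\bar x=(x^*)^\circ$.

By fusing points, every object of $\TT$ is unitarily isomorphic to a single point
colored by an object of $\CC$. We fix such isomorphisms and use them tacitly.
Then \eqref{disc} and \eqref{arc} give
\begin{equation}\label{tube}
\TT(X,Y)=\bigoplus_{V\in\Irr}\Hom(V\ot X,Y\ot V).
\end{equation}
The tube $[V,\phi]$ has a ring colored by $V$ which meets the radial strand at a
vertex $\phi$. Let $r_{X,V}\in\TT(X\ot V,V\ot X)$ be the unitary tube which
carries $V$ around the circle. Then
\begin{equation}\label{gen}
[V,\phi]=(\mathrm{cap}\ot1_Y)\;r_{\bar V\ot Y,V}\;(1_{\bar V}\ot\phi)\;
(\mathrm{cup}\ot1_X).
\end{equation}
For empty boundary conditions we write $\partial_V=[V,1_V]$.

The formula $\tau[V,\phi]=\delta_{V,\one}\Tr\phi$ defines a trace on $\TT$. For
the inner product $\ip xy=\tau(y^*x)$ the sum \eqref{tube} is orthogonal, and
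$\ip{[V,\phi]}{[V,\psi]}=d_V^{-1}\Tr(\psi^*\phi)$, see \cite{GJ}. We denote by
$\BB(X,Y)$ any orthonormal basis consisting of tubes $[V,\phi]$. Its image under
$x\mapsto\bar x$ is a basis of the same kind. By Lemma~\ref{lmult} each $V$ occurs
at most $\dim X\dim Y$ times in $\BB(X,Y)$, and always with $\|\phi\|^2\le d_X$.

A \emph{module} is a linear functor $\sig$ from $\TT$ to vector spaces.
Equivalently, it is a linear functor on $\CC$ together with natural isomorphisms
$r_{X,V}\colon\sig(X\ot V)\to\sig(V\ot X)$ such that
$r_{X,V\ot V'}=r_{V'\ot X,V}\,r_{X\ot V,V'}$. It is \emph{unitary} if the
$\sig(X)$ are separable Hilbert spaces and $\sig(x^*)=\sig(x)^*$. In that case
\eqref{gen} gives
\begin{equation}\label{ubound}
\|\sig[V,\phi]\|\le d_V\|\phi\| .
\end{equation}
The conjugate module is defined by $\bar\sig(\bar x)=\ol{\sig(x)}$. Unitary
modules are the same as unitary representations of $G_q$, the $\sig(X)$ being the
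multiplicity spaces for the maximal compact quantum subgroup \cite{NY}. The
trivial representation is $\varepsilon(X)=A(D;X)$.

\subsection{The principal series and the Plancherel formula}
For $\mu\in P$ and $t\in T_\Cset$ define a module by taking a weight space:
\[
\sig_{\mu,t}(X)=X_\mu,\qquad r_{X,V}(\xi\ot v)=tv\ot\xi .
\]
Let $e_j$ be an orthonormal basis of $V$ of weights $\nu_j$. The coefficients of
the cup and the cap in \eqref{gen} are mutually inverse, so
\begin{equation}\label{ps}
\sig_{\mu,t}[V,\phi]\,\xi=\sum_j t^{\nu_j}(1\ot e_j^*)\,\phi(e_j\ot\xi).
\end{equation}
In particular the Wilson tubes $w_L^+=[L,c_{L,X}]$, $w_L^-=[L,c_{X,L}^{-1}]$ and
the full rotation $r_{\one,X}$ act by scalars:
\begin{equation}\label{scalars}
\sig_{\mu,t}(w_L^\pm)=\ch_L(q^{\pm\mu}t),\qquad \sig_{\mu,t}(r_{\one,X})=t^\mu .
\end{equation}
The modules with $t\in T$ are unitary and form the \emph{principal series}. They
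satisfy $\bar\sig_{\mu,t}=\sig_{-\mu,t^{-1}}$, and \eqref{ps} improves
\eqref{ubound} to
\begin{equation}\label{tbound}
\|\sig_{\mu,t}[V,\phi]\|\le\dim V\,\|\phi\| .
\end{equation}

Let $\Omega$ be a Borel fundamental domain for $W$ in $P\times T$. We identify a
point $(\mu,t)$ with the module $\pi=\sig_{\mu,t}$, and give $\Omega$ the measure
\[
d\pi=\prod_{\beta\in\Delta_+}
\bigl|q^{(\mu,\beta)/2}\,t^{\beta}-q^{-(\mu,\beta)/2}\bigr|^2\,dt ,
\]
where $dt$ is the Haar probability measure of $T$.

\begin{theorem}[\cite{VY1,VY2}]\label{tpl}
(i) The principal series modules are irreducible. Two of them are unitarily
equivalent exactly when their parameters are conjugate under $W$.

(ii) The map $x\mapsto(\pi(x))_\pi$ extends to a unitary from the completion of
$\TT(X,Y)$ onto $\int_\Omega^\oplus\HS(\pi(X),\pi(Y))\,d\pi$, where $\HS$ denotes
Hilbert--Schmidt operators. In particular
\begin{equation}\label{pl}
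\int_\Omega\tr\pi(xy^*)\,d\pi=\ip xy .
\end{equation}
\end{theorem}

Voigt and Yuncken state this for the convolution algebra of $G_q$. Under the
Morita equivalence of \cite{NY} their principal series becomes $\sig_{\mu,t}$ by
Frobenius reciprocity (see Lemma~\ref{ldress}(i)). On the isotypic component of a
simple object $X$ the Plancherel weight becomes $d_X\tau$, and the trace weighted
by the Duflo--Moore operators becomes $d_X\tr$.

\section{The Haar inner product for bordered surfaces}\label{shaar}

\subsection{Definition}
Cut a bordered surface into discs along disjoint arcs $e$. By \eqref{arc},
$A(\Sig;X)$ is a direct sum, over colorings $N_e\in\Irr$ of the arcs, of tensor
products of the spaces \eqref{disc}. Give each of the latter the inner product
$\ip ab=b^*a$, which is invariant under cyclic rotation of the legs. Declare the
direct sum orthogonal, and give each summand the weight $\prod_e d_{N_e}^{-1}$.
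These weights are those of the Schur orthogonality relations for the Haar
integral on $\Cset_q[K]$, cf.\ \cite[Proposition 5.1]{RY}. For the annulus we
recover the inner product on $\TT$.

\begin{proposition}\label{pinner}
This inner product does not depend on the arcs. It is invariant under orientation
preserving diffeomorphisms, and $\ip{xa}{b}=\ip{a}{x^*b}$ for every tube $x$
acting at a boundary circle.
\end{proposition}

\begin{proof}
Let $V,V'$ be simple, $a\in\Hom(\one,X\ot V)$ and $b\in\Hom(\one,X\ot V')$. By
Schur's lemma, contracting $a$ with $b^*$ along $X$ gives
$\delta_{V,V'}d_V^{-1}\ip ab\,1_V$. Hence adding an arc inside one of the discs
does not change the inner product. Any two systems of arcs are related by
isotopies and by adding and removing arcs \cite{Ha}. To move the end of an arc
past a marked point, add a parallel arc and remove the old one. This proves the
first two claims. The last one is clear for morphisms of $\CC$, which act inside
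one disc. It holds for the $r_{X,V}$ because they are induced by diffeomorphisms,
and then for all tubes by \eqref{gen}.
\end{proof}

In particular \eqref{arc} is an orthogonal decomposition with weights $d_V^{-1}$
for every arc $\beta$.

\subsection{A gluing formula}
Let $\ga$ be a simple closed curve in the interior of $\Sig$, possibly
contractible, and let $\Sig_\ga$ be the cut surface. Gluing defines maps
\[
\gl\colon A(\Sig_\ga;X,Z,\bar Z)\to A(\Sig;X),
\]
whose images span $A(\Sig;X)$ as $Z$ varies.

\begin{proposition}\label{pglue}
Let $\Sig$ be bordered, $a\in A(\Sig_\ga;X,Z,\bar Z)$ and
$b\in A(\Sig_\ga;X,Z',\bar Z')$. Then
\begin{equation}\label{glue}
\ip{\gl a}{\gl b}=\sum_{y\in\BB(Z,Z')}\ip{(y\ot\bar y)a}{b},
\end{equation}
and only finitely many terms are nonzero.
\end{proposition}

\begin{proof}
Choose an arc $\beta$ which starts on $\partial\Sig$, follows a path towards
$\ga$, runs once alongside $\ga$, and returns parallel to the path. Cutting
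$\Sig_\ga$ along $\beta$ gives the disjoint union of a bordered surface $\Sig'$
and an annulus bounded by one copy of $\ga$. Cutting $\Sig$ along $\beta$ gives
$\Sig'$ with this annulus attached as a collar. Both sides of \eqref{glue}
decompose along $\beta$ with the same weights, and the formula is symmetric in
the two copies of $\ga$.

We may therefore assume that $a=a'\ot s$ and $b=b'\ot s'$, where $a',b'$ are nets
on $\Sig'$, $s\in\TT(Z,N)$ and $s'\in\TT(Z',N)$. Then $\gl a=sa'$, and $\bar y$
acts on the annulus by $s\mapsto sy^*$. Since $\ip{sy^*}{s'}=\ip{s'^*s}{y}$, the
right hand side of \eqref{glue} is the finite sum
\[
\sum_y\ip{s'^*s}{y}\ip{ya'}{b'}=\ip{s'^*s\,a'}{b'}=\ip{sa'}{s'b'}.\qedhere
\]
\end{proof}

\subsection{Decay of matrix coefficients}

\begin{proposition}\label{pdecay}
Let $\Sig$ be connected with $n\ge1$ boundary circles, $a\in A(\Sig;X)$ and
$b\in A(\Sig;Y)$. There is a constant $C$ such that
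\begin{equation}\label{decay}
\bigl|\ip{(x_1\ot\dots\ot x_n)a}{b}\bigr|\le C\,d_{V_1}^{\,\chi(\Sig)}
\end{equation}
for all $x_i=[V_i,\phi_i]\in\BB(X_i,Y_i)$. For each $V_1$ the left hand side is
nonzero for at most $C$ tuples $(x_i)$. For these tuples $d_{V_i}/d_{V_1}$ and
$\dim V_i/\dim V_1$ lie in $[C^{-1},C]$.
\end{proposition}

\begin{proof}
Cut $\Sig$ into a single disc along $m=1-\chi(\Sig)$ arcs. We may assume that $a$
and $b$ each consist of one vertex in this disc, denoted by the same letter, and
that they cross the arc $e$ in simple objects $N_e$ and $N_e'$.

Suppose that $e$ joins the circles $i$ and $j$. The net $(x_1\ot\dots\ot x_n)a$
crosses $e$ in $V_i\ot N_e\ot\bar V_j$. Write the projection of this object onto
its $N_e'$-isotypic part as $\sum uu^*$, with isometries
$u\colon N_e'\to V_i\ot N_e\ot\bar V_j$. Since the arcs connect all boundary
circles, Lemma~\ref{lmult}(i) gives the last two claims. It also bounds the number
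of terms in $\sum uu^*$.

Each term puts one new vertex on either side of $e$. After bending legs, these
are morphisms
\[
V_i\ot N_e\to N_e'\ot V_j,\qquad V_j\ot\bar N_e\to\bar N_e'\ot V_i .
\]
Each of them, say $\psi$, has $\Tr(\psi^*\psi)=d_{N_e'}$. So
$\|\psi\|=O(d_{V_1}^{-1/2})$ by Lemma~\ref{lmult}(ii).

Inside the disc the pieces of the $n$ rings now form a single ring around $a$. It
meets the legs of $a$ at vertices $\psi_1,\dots,\psi_{2m+n}$, namely the $2m$ new
ones and the $\phi_i$. Open the ring at a point where its color is $V_1$. The
contribution to the inner product is $\prod_e d_{N_e'}^{-1}$ times the quantum
trace of the endomorphism
\[
(b^*\ot1)\,(1\ot\psi_{2m+n})\cdots(\psi_1\ot1)\,(1\ot a)
\]
of $V_1$. The norms $\|\phi_i\|$ are bounded, so this trace is
$O(d_{V_1}\cdot d_{V_1}^{-m})$.
\end{proof}

When $a$ and $b$ are empty, each $u$ is a normalized cup, and the proof gives
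\begin{equation}\label{vac}
\ip{(\partial_{V_1}\ot\dots\ot\partial_{V_n})\emptyset}{\emptyset}
=\delta_{V_1=\dots=V_n}\;d_{V_1}^{\,\chi(\Sig)} .
\end{equation}
Thus the exponent in \eqref{decay} is sharp.

\section{The modular functor}\label{smain}

\subsection{Definitions}
Let $\Sig$ be connected. Label $n$ of its boundary circles by unitary modules
$\sig_1,\dots,\sig_n$, and call the remaining circles \emph{free}. Write
$\sig(X)$ for the algebraic tensor product of the $\sig_i(X_i)$, and $\BB(X,Y)$
for the product of the bases $\BB(X_i,Y_i)$. Boundary conditions on free circles
are fixed and left out of the notation. Define $A(\Sig;\sig)$ as the quotient of
$\bigoplus_XA(\Sig;X)\ot\ol{\sig(X)}$ by the relations
\begin{equation}\label{rel}
xa\ot\bar v=a\ot\ol{\sig(x^*)v},
\end{equation}
where $x$ is a tube at a labelled circle. If $\Sig$ is bordered, put
\begin{equation}\label{form}
\ip{a\ot\bar v}{b\ot\bar w}=\sum_{x\in\BB(X,Y)}\ip{xa}{b}\,\ip{w}{\sig(x)v}.
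\end{equation}
If $\Sig$ is closed and $a,b$ are nets, choose a disc $D$ disjoint from both and
put
\begin{equation}\label{closed}
\ip ab=\sum_{V\in\Irr}d_V\,\ip{\partial_Va}{b}_{\Sig\setminus D}.
\end{equation}

We call $(\Sig;\sig)$ \emph{stable} if there are no free circles and
$\chi(\Sig)+k<0$, where $k$ is the number of labels outside the principal series.
A disconnected surface is stable if its components are. Its space and its form
are the tensor products of those of the components.

\subsection{Statement of the main result}

\begin{theorem}\label{tmain}
Let $(\Sig;\sig)$ be stable.

(i) The series \eqref{form}, respectively \eqref{closed}, converges absolutely.
It defines a positive semidefinite Hermitian form on $A(\Sig;\sig)$, independent
of all choices. Denote by $\HH(\Sig;\sig)$ the completion of the quotient by its
null space.

(ii) Diffeomorphisms preserving the orientation, the boundary parametrizations
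and the labels induce unitaries between these spaces. In particular the mapping
class group of $\Sig$ acts unitarily on $\HH(\Sig;\sig)$. Filling in a disc gives
a unitary $\HH(\Sig\setminus D;\sig,\varepsilon)\cong\HH(\Sig;\sig)$.

(iii) Let $\ga$ be a simple closed curve such that $(\Sig_\ga;\sig,\pi,\bar\pi)$
is stable for $\pi\in\Omega$. There is a unitary
\[
\FF_\ga\colon\HH(\Sig;\sig)\longrightarrow
\int_\Omega^\oplus\HH(\Sig_\ga;\sig,\pi,\bar\pi)\,d\pi ,
\]
given for $a\in A(\Sig_\ga;X,Z,\bar Z)$ by
\begin{equation}\label{F}
\FF_\ga(\gl a\ot\bar v)(\pi)=a\ot\ol{v\ot1_{\pi(Z)}},
\qquad 1_{\pi(Z)}\in\pi(Z)\ot\ol{\pi(Z)} .
\end{equation}
These unitaries are natural under diffeomorphisms, and those for disjoint curves
commute.

(iv) Under $\FF_\ga$ the Dehn twist along $\ga$, taken in the direction of
$r_{\one,Z}$, becomes multiplication by $t^\mu$. Insertion of the tube $w_L^\pm$
along $\ga$ becomes multiplication by $\ch_L(q^{\pm\mu}t)$.
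\end{theorem}

The proof occupies the rest of this section. We may assume that $\Sig$ is
connected.

\subsection{Proof: convergence, and surfaces with a free circle}\label{ssfree}
Let $(\Sig;\sig)$ be stable and bordered. By Proposition~\ref{pdecay},
\eqref{ubound} and \eqref{tbound}, the terms of \eqref{form} with $V_1=V$ have
total absolute value at most
\begin{equation}\label{major}
C\,(\dim V)^n\,d_V^{\,\chi(\Sig)+k}\le C\,(\dim V)^n\,d_V^{-1}.
\end{equation}
By \eqref{zeta} the series converges absolutely, and uniformly in the parameters
$t$ of the principal series labels. It is therefore continuous in them. This also
provides the measurable structure in part (iii).

\begin{lemma}\label{lfree}
Suppose that $\Sig$ is connected and has a free circle. Then, for arbitrary
unitary labels, the sum \eqref{form} is finite and defines a positive definite
form on $A(\Sig;\sig)$.
\end{lemma}

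\begin{proof}
As in Proposition~\ref{pglue}, cut off a collar of each labelled circle by an arc
with both ends on a free circle. Let $\Sig'$ be what remains. We get an orthogonal
decomposition, with positive weights,
\[
A(\Sig;X)=\bigoplus_{N\in\Irr^n}\Bigl(\bigotimes_i\TT(N_i,X_i)\Bigr)
\ot A(\Sig';N).
\]
Hence $(s\ot a')\ot\bar v\mapsto a'\ot\ol{\sig(s^*)v}$ is an isomorphism of
$A(\Sig;\sig)$ onto $\bigoplus_NA(\Sig';N)\ot\ol{\sig(N)}$. Since
$\ip{xs}{s'}=\ip{x}{s's^*}$, we have
\[
\sum_x\ip{xs}{s'}\ip{w}{\sig(x)v}=\ip{w}{\sig(s's^*)v}
=\ip{\sig(s'^*)w}{\sig(s^*)v},
\]
with finitely many nonzero terms. So \eqref{form} becomes a weighted direct sum of
tensor product inner products.
\end{proof}

\subsection{Proof: positivity when there is a principal series label}
\label{sspos}
Let $(\Sig;\sig)$ be stable, with $\sig_1=\pi$ in the principal series. Regard the
first circle as free. By Lemma~\ref{lfree} and Proposition~\ref{pinner},
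\[
M=A(\Sig;\sig_2,\dots,\sig_n)
\]
is a module with positive definite inner products satisfying
$\ip{y\xi}{\eta}=\ip{\xi}{y^*\eta}$. For $\xi\in M(X)$ and $\eta\in M(Y)$ put
\[
\Phi_\pi(\xi,\eta)=\sum_{x\in\BB(X,Y)}\ip{x\xi}{\eta}\,\pi(x)^*
\;\colon\ \pi(Y)\to\pi(X).
\]
Then \eqref{form} reads
$\ip{\xi\ot\bar v}{\eta\ot\bar w}=\ip{\Phi_\pi(\xi,\eta)w}{v}$.

By \eqref{ps} and \eqref{major}, the terms with $V=L(\la)$ form a trigonometric
polynomial in $t$ of degree $O(|\la|)$ whose norm is exponentially small in
$|\la|$. So $\Phi_\pi(\xi,\eta)$ is real analytic in $t$. It vanishes for all but
finitely many $\mu$, since $X$ has finitely many weights. Integrating term by term
and using \eqref{pl}, we obtain
\begin{equation}\label{spec}
\ip{y\xi}{\eta}=\int_\Omega\tr\bigl(\pi(y)\Phi_\pi(\xi,\eta)\bigr)\,d\pi,
\qquad y\in\TT(X,Y).
\end{equation}
By Theorem~\ref{tpl} and continuity, \eqref{spec} determines $\Phi_\pi(\xi,\eta)$
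for every $\pi$. Consequently $\Phi_\pi$ does not depend on the bases, and
\[
\Phi_\pi(y\xi,\eta)=\pi(y)\Phi_\pi(\xi,\eta),\qquad
\Phi_\pi(\xi,\eta)^*=\Phi_\pi(\eta,\xi).
\]
So the form is Hermitian and respects \eqref{rel}. Moreover
\[
\int_\Omega\tr\bigl(\pi(y)\Phi_\pi(\xi,\xi)\pi(y)^*\bigr)\,d\pi=\|y\xi\|^2\ge0,
\qquad y\in\TT(X,X).
\]
The sections $\pi(y)$ are dense in $L^2$, and $\Phi_\pi(\xi,\xi)$ is bounded.
Hence $\Phi_\pi(\xi,\xi)\ge0$ for almost all $\pi$, and by continuity for all
$\pi$. Finally, taking $X=\bigoplus X_j$, any finite sum $\sum\xi_j\ot\bar v_j$
can be written as a single $\xi\ot\bar v$. This proves part (i) in the present
case.

\subsection{Proof: closed surfaces}

\begin{lemma}\label{lclosed}
Let $\Sig$ be closed of genus at least two. Then \eqref{closed} converges
absolutely, does not depend on $D$, and defines a sesquilinear form on $A(\Sig)$.
Formula \eqref{glue} holds for this form and every simple closed curve $\ga$, with
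an absolutely convergent series.
\end{lemma}

\begin{proof}
Fix two nets. For a curve $\ga$ transverse to both, let $I_\ga$ be the right hand
side of \eqref{glue} formed from the cut nets. Apply Proposition~\ref{pdecay} to
each component of $\Sig_\ga$. Euler characteristics add, so $I_\ga$ is dominated
by $C\sum_Vd_V^{\,\chi(\Sig)}<\infty$.

If $\ga'$ is disjoint from $\ga$, form the analogous double series on the surface
cut along both curves. Since $\Sig$ is connected, Proposition~\ref{pdecay} shows
that the color of one ring leaves a bounded number of choices for the other, all
of comparable quantum dimension. So the double series converges absolutely too. By
Proposition~\ref{pglue} for the bordered surfaces $\Sig_\ga$ and $\Sig_{\ga'}$,
its two iterated sums are $I_\ga$ and $I_{\ga'}$. Given any two curves, there is a
small circle disjoint from both. Hence $I_\ga$ does not depend on $\ga$.

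For $\ga=\partial D$ the basis consists of the $\partial_V$, and the disc
contributes the factor $d_V$. So $I_\ga$ is the series \eqref{closed}. Each
defining relation of $A(\Sig)$ takes place in a disc. Choosing $D$ outside that
disc shows that \eqref{closed} respects the relation.
\end{proof}

\subsection{Proof: factorization}
Let $\ga$ be as in part (iii). Every component of $\Sig_\ga$ has a principal
series label, so Section~\ref{sspos} applies to it. Take
$a\in A(\Sig_\ga;X,Z,\bar Z)$ and $b\in A(\Sig_\ga;Y,Z',\bar Z')$. The inner
product of the corresponding vectors \eqref{F} at the point $\pi$ is
\[
\sum_{x\in\BB(X,Y)}\ \sum_{y,y'\in\BB(Z,Z')}
\ip{(x\ot y\ot\bar y')a}{b}\,\ip{w}{\sig(x)v}\,\tr\pi(y'y^*).
\]
This series converges absolutely and uniformly, and it is supported on a set of
finite measure. By \eqref{pl}, integration over $\Omega$ replaces the last factor
by $\delta_{y,y'}$. Proposition~\ref{pglue} or Lemma~\ref{lclosed} then gives
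\begin{equation}\label{isom}
\int_\Omega\bigl\langle a\ot\ol{v\ot1_{\pi(Z)}},\,b\ot\ol{w\ot1_{\pi(Z')}}
\bigr\rangle\,d\pi=\ip{\gl a\ot\bar v}{\gl b\ot\bar w}.
\end{equation}

We can now finish part (i). A stable connected surface with no principal series
label, in particular a closed one, has genus at least two. Take for $\ga$ a
nonseparating curve. Then \eqref{isom} exhibits the form as an integral of
positive Hermitian forms which respect \eqref{rel} and involve no choices.

Part (ii) follows from the independence of choices and from
Proposition~\ref{pinner}. Its last claim is \eqref{glue} for $\ga=\partial D$.

By \eqref{isom}, $\FF_\ga$ is a well defined isometry. To see that it is onto,
fix $a\in A(\Sig_\ga;X,Z',\bar Z)$ and $v\in\sig(X)$. For $y\in\TT(Z',Z)$ the
relation \eqref{rel} gives
\[
\FF_\ga\bigl(\gl(ya)\ot\bar v\bigr)(\pi)=a\ot\ol{v\ot\pi(y)^*}.
\]
The sections $\pi(y)^*$ are dense among the square integrable sections $\zeta$ of
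$\pi(Z')\ot\ol{\pi(Z)}$, by Theorem~\ref{tpl}. The map
$\zeta\mapsto a\ot\ol{v\ot\zeta}$ is bounded, by the uniform estimate of
Section~\ref{ssfree}. So the range of $\FF_\ga$ contains $a\ot\ol{v\ot\zeta}$ for
all $\zeta$. As $a$, $v$, $\zeta$ vary, these sections form a family stable under
$L^\infty(\Omega)$, and countably many of them span a dense subspace of every
fiber. Hence $\FF_\ga$ is onto. Naturality and commutativity are visible in
\eqref{F}.

The operators in part (iv) send $\gl a$ to $\gl(ya)$, with $y=r_{\one,Z}$ or
$y=w_L^\pm$. So part (iv) follows from the last display and \eqref{scalars}. This
completes the proof of Theorem~\ref{tmain}. \qed

\section{Quantum Liouville measures}\label{strace}

\subsection{The skein algebra and its involution}
The space $\Sk(\Sig)=A(\Sig;\emptyset)$ is an algebra: $ab$ is obtained by drawing
$a$ over $b$ and coloring the crossings by the braiding. For bordered $\Sig$ the
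\emph{Haar functional} is $H(a)=\ip a1$, cf.\ \cite{AGS,BFK}.

Taking the adjoint of the transpose of a morphism defines a conjugate linear
functor $X\mapsto\bar X$, $f\mapsto\bar f$, which reverses tensor products. By
\eqref{cstar} it sends $c_{X,Y}$ to $c_{\bar Y,\bar X}$. With $c_{\bar X,\bar Y}$
or $c_{\bar Y,\bar X}^{-1}$ as tensor structure, it therefore becomes a conjugate
linear ribbon autoequivalence $\Theta_+$ or $\Theta_-$ of $\CC$. These two are
mutually inverse, and the twist is a monoidal isomorphism between them. So they
induce the same conjugate linear involutive automorphism $a\mapsto a^\vee$ of
$\Sk(\Sig)$. It reverses the orientation of every colored link.

\begin{lemma}\label{lvee}
If $\Sig$ is connected and bordered, then
$\ip ab=H(ab^\vee)=H(b^\vee a)$ for all $a,b\in\Sk(\Sig)$.
\end{lemma}

\begin{proof}
Cut $\Sig$ into one disc along $m$ arcs. Let $a,b$ consist of one vertex each,
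with simple colors $N_e,N_e'$ on the arcs. To compute $H(ab^\vee)$ we project
$N_e\ot\bar N_e'$ onto its invariants at each arc. This gives zero unless
$N_e=N_e'$, and otherwise $d_{N_e}^{-1}$ times a cap followed by a cup.

What remains in the disc is a graph with two vertices, in which the $j$-th leg of
one is joined to the $j$-th leg of the other, $1\le j\le2m$. Draw the vertices
side by side. Any two strands cross once, and since $a$ lies over $b^\vee$, their
heights are ordered by $j$. Thus they form a half twist braid. The vertex of
$b^\vee$ is $\bar b$ followed by a half twist braid, whose sign depends on the
choice of $\Theta_\pm$. Choose it so that the two braids cancel. We are left with
the graph computing $b^*a$, except for curls on the strands. Hence
\[
H(ab^\vee)=\ip ab\prod_e\theta_{N_e}^{k_e},
\]
with integers $k_e$ that do not depend on the colors. Now let $a=b$ be the simple
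loop of color $V$ which crosses only the arc $e$. Then $\ip aa=1$ and
$H(aa^\vee)=\dim\Hom(\one,V\ot\bar V)=1$. So $\theta_V^{k_e}=1$ for all $V$. The
second equality is proved in the same way, with the other choice of $\Theta_\pm$.
\end{proof}

\subsection{Positive traces and Wilson loops}
Let $\Sig$ be connected, with $n\ge0$ boundary circles and $\chi(\Sig)<0$. If
$n\ge1$, the classical symplectic leaves are obtained by fixing the conjugacy
classes of the boundary holonomies. Accordingly, for $\mathbf t\in T^n$ we put
\[
H_{\mathbf t}(a)=\sum_{V_1,\dots,V_n}
H\bigl((\partial_{V_1}\ot\dots\ot\partial_{V_n})\,a\bigr)
\prod_i\ol{\ch_{V_i}(t_i)} ,
\]
and $\HH_{\mathbf t}=\HH(\Sig;\sig_{0,t_1},\dots,\sig_{0,t_n})$. If $n=0$, these
symbols stand for the functional $H_\Sig$ of \eqref{i1} and for $\HH(\Sig)$.

\begin{theorem}\label{ttrace}
(i) The functional $H_{\mathbf t}$ is a well defined trace on $\Sk(\Sig)$,
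invariant under the mapping class group, and $H_{\mathbf t}(aa^\vee)\ge0$ for all
$a$. If $n\ge1$, then $H=\int_{T^n}H_{\mathbf t}\,d\mathbf t$, where $d\mathbf t$
is the product of the probability measures in Weyl's integration formula.

(ii) The Hilbert space of the form $H_{\mathbf t}(ab^\vee)$ is $\HH_{\mathbf t}$.
Left and right multiplications act on the image of $\Sk(\Sig)$ in it, and
$\ip{fa}{b}=\ip{a}{bf^\vee}$ for all $f\in\Sk(\Sig)$.

(iii) Let $\ga$ be a simple closed curve, neither contractible nor parallel to the
boundary, colored by $L$. The closures of left and right multiplication by this
loop are normal operators. Under $\FF_\ga$ they are the multiplication operators
by the two functions $\ch_L(q^{\pm\mu}t)$.
\end{theorem}

\begin{proof}
The loops $\partial_V$ are central, and $H$ is a trace by Lemma~\ref{lvee}. Let
$v_0$ be the unit vector of $\bigotimes\sig_{0,t_i}(\one)=\Cset$. Comparing with
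\eqref{form} and \eqref{closed}, the same lemma gives
\[
H_{\mathbf t}(ab^\vee)=H_{\mathbf t}(b^\vee a)=\ip{a\ot\bar v_0}{b\ot\bar v_0}.
\]
By irreducibility $v_0$ generates the tensor product of the labels. So by
\eqref{rel} the vectors $a\ot\bar v_0$ are dense in $\HH_{\mathbf t}$. Parts (i)
and (ii) now follow from Theorem~\ref{tmain}, the integral formula being the
orthogonality of characters.

The two operators in (iii) insert the tubes $w_L^\pm$. By
Theorem~\ref{tmain}(iv) they are restrictions of the stated multiplication
operators. Call one of the latter $N$. Since
$\ol{\ch_L(q^{\mu}t)}=\ch_{\bar L}(q^{-\mu}t)$, the image of $\Sk(\Sig)$ is stable
under $N$ and $N^*$. Each of its vectors is supported on finitely many $\mu$, and
so is analytic for $N^*N$. By Nelson's theorem this image is a core for $N^*N$,
and hence for $N$.
\end{proof}

By \eqref{vac} the total mass of the quantum measure is
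\[
H_{\mathbf t}(1)=\sum_Vd_V^{\,\chi(\Sig)}\prod_i\ch_V(t_i).
\]
This is the partition function of $q$-deformed two dimensional Yang--Mills theory
at zero area, cf.\ \cite{GRRY}.

\subsection{Semiclassical limit}
Let $\Sig$ be closed of genus $g\ge2$. A framed link $a$ in $\Sig\times[0,1]$,
colored by dominant weights, defines an element of $\Sk(\Sig)$ for every $q$. It
also defines a function $f_a$ on the moduli space $\mathcal M$ of flat
$K$-connections, namely the product of the characters of the holonomies along its
components.

\begin{proposition}
Let $d\mathrm{vol}$ be the Liouville measure of $\mathcal M$, normalized to have
mass one. Then
\[
\lim_{q\to1}\frac{H_\Sig(a)}{H_\Sig(1)}=\int_{\mathcal M}f_a\,d\mathrm{vol}.
\]
\end{proposition}

\begin{proof}
Move $a$ off a disc $D$. The number $H(\partial_Va)$ is built from $R$-matrices,
cups, caps and projections onto invariants, so it is continuous in
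$q\in[1,\infty)$. The same holds for $\|a\|^2=H(aa^\vee)$. The proof of
Proposition~\ref{pdecay} is valid for $q=1$ as well. Its constant involves only
$\|a\|$ and the ordinary and quantum dimensions of finitely many fixed modules.
Hence, for $1\le q\le2$,
\[
|d_VH(\partial_Va)|\le C\,d_V^{\,2-2g}\le C\,(\dim V)^{-2},
\]
which is summable by Weyl's dimension formula. So $H_\Sig(a)$ tends to
\[
\sum_V\dim V\int_{K^{2g}}f_a\cdot\ch_V\Bigl(\prod_j[k_j,k_j']\Bigr)\,dk\,dk' ,
\]
where $f_a$ is now computed on $\Sig\setminus D$. This series converges
absolutely. It is therefore the limit, as the time tends to zero, of the integral
of $f_a$ against the heat kernel of $K$ evaluated at $\prod_j[k_j,k'_j]$. By
Sengupta's theorem \cite{Se}, for every continuous invariant function on $K^{2g}$
that limit is a fixed positive multiple of its integral over $\mathcal M$.
\end{proof}

In particular, the normalized matrix coefficients of the mapping class group
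between links converge to those of its action on $L^2(\mathcal M)$.

\section{An application: the spectrum of a pants decomposition}\label{sfusion}

\subsection{The fusion rules}
Let $\Pi$ be a pair of pants, and put $\pi_i=\sig_{\mu_i,t_i}$ with $t_i\in T$.

\begin{theorem}\label{tfusion}
If $\mu_1+\mu_2+\mu_3\notin Q$, then $\HH(\Pi;\pi_1,\pi_2,\pi_3)=0$. Otherwise,
for all $t_1$ and $t_2$, this space is nonzero for almost all $t_3$.
\end{theorem}

Now let $\Sig$ be closed of genus $g\ge2$, cut into pairs of pants by oriented
curves $\ga_1,\dots,\ga_{3g-3}$. Call $(\mu_j,t_j)_j\in\Omega^{3g-3}$
\emph{admissible} if for each pair of pants the sum of the weights $\pm\mu_j$ of
its three boundary circles lies in $Q$. The signs are given by the orientations.

\begin{corollary}\label{cspec}
The space $\HH(\Sig)$ is the direct integral, over the admissible points of
$\Omega^{3g-3}$, of the tensor products of the spaces of the pairs of pants.
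Almost all of these fibers are nonzero. The Dehn twists and the Wilson loops along
the $\ga_j$ act on them by $t_j^{\mu_j}$ and $\ch_L(q^{\pm\mu_j}t_j)$.
\end{corollary}

This follows from Theorems~\ref{tmain} and \ref{tfusion} and Fubini's theorem. If
two circles of a pair of pants are glued to each other, we take them as the first
two in Theorem~\ref{tfusion}.

\subsection{The dressing action}
Regard objects of $\CC$ as right comodules $v\mapsto v_{(0)}\ot v_{(1)}$ over
$\Cset_q[G]$, and let $U_q\g$ act on $\Cset_q[G]$ by right translations. Fix
$(\mu,t)\in P\times T$ and put $s=q^{2\rho}t^{-1}$. The subspace
\[
E=\{f\in\Cset_q[G]\mid f(K_ix)=q^{-(\mu,\alpha_i)}f(x)\text{ for all }i,\,x\}
\]
is a direct sum of objects of $\CC$. It is stable under the twisted adjoint action
\[
f\triangleleft c=c_{(2)}(s)\,S(c_{(1)})\,f\,c_{(3)},\qquad c\in\Cset_q[G],
\]
which is dual to a dressing action on $U_q\g$:
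\begin{equation}\label{dress}
(f\triangleleft c)(x)=c\bigl(S(x_{(1)})\,s\,x_{(3)}\bigr)\,f(x_{(2)}).
\end{equation}
This is the Yetter--Drinfeld model of the principal series \cite{VY1}. That is,
the maps
\[
e_V\colon E\ot V\to V\ot E,\qquad
f\ot v\mapsto v_{(0)}\ot f\triangleleft v_{(1)},
\]
are isomorphisms of $U_q\g$-modules, natural and multiplicative in $V$. So a
strand colored by $E$ can be laid across any net. Only finitely many summands of
$E$ are involved in evaluating such a picture on a given vector.

Adding a radial $E$-strand to every tube turns a module $\sig$ into a module
$\sig^E$ with $\sig^E(X)=\sig(E\ot X)$. Here $\sig$ is extended to algebraic
direct sums. For $\sig=\sig_{\mu',t'}$ the new rotations are given by
\begin{equation}\label{rot}
r_{X,V}^{-1}(f\ot v\ot\xi)=(f\triangleleft v_{(1)})\ot\xi\ot t'^{-1}v_{(0)}.
\end{equation}

\begin{lemma}\label{ldress}
(i) The module $\varepsilon^E$ is isomorphic to $\sig_{\mu,t}$.

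(ii) For all $\nu,\nu'\in Q_+$ the module $(\sig_{\mu',t'})^E$ has a subquotient
isomorphic to $\sig_{\mu'',t''}$, where
\[
\mu''=\mu+\mu'-\nu+\nu',\qquad t''=t\,t'\,q^{-2\rho-\nu-\nu'} .
\]
\end{lemma}

\begin{proof}
(i) The rotation of invariant vectors is
$\sum\xi\ot v\mapsto\sum q^{2\rho}v\ot\xi$. So $\varepsilon$ is a submodule of
$\sig_{0,q^{2\rho}}$. Evaluation of $f$ at $1$ identifies the invariants of
$E\ot X$ with $X_\mu$. Since $(f\triangleleft c)(1)=c(s)f(1)$, it turns
\eqref{rot} into $v\ot\xi\mapsto\xi\ot q^{-2\rho}sv=\xi\ot t^{-1}v$.

(ii) Write $U_{\kappa,\kappa'}=U^-_{-\kappa}U^+_{\kappa'}$, and order the pairs
$(\kappa,\kappa')\in Q_+^2$ componentwise. Let $E_1\subset E$ consist of the
functions vanishing on $U_{\kappa,\kappa'}$ for all $(\kappa,\kappa')<(\nu,\nu')$.
Let $E_0\subset E_1$ consist of those which also vanish on $U_{\nu,\nu'}$. Both
are sums of weight spaces. The functions in $E$ separate the points of $U^-U^+$,
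because the modified quantized enveloping algebra acts faithfully on the sum of
the finite dimensional modules, cf.\ \cite[Chapter 23]{L}. Hence $E_1/E_0\ne0$.
This quotient has weight $-\mu+\nu-\nu'$.

For $x\in U_{\nu,\nu'}$ the iterated coproduct is $q^{-\nu}\ot x\ot q^{\nu'}$ plus
terms whose middle factor is a monomial in the $K_i^{\pm1}$ times an element of
some $U_{\kappa,\kappa'}$ with $(\kappa,\kappa')<(\nu,\nu')$. By \eqref{dress},
$E_0$ and $E_1$ are stable under $\triangleleft$, and $c$ acts on $E_1/E_0$ by the
scalar $c(sq^{\nu+\nu'})$. By \eqref{rot} the spaces $(E_j\ot X)_{\mu'}$ form
submodules for $j=0,1$, and their quotient is a nonzero multiple of
$\sig_{\mu'',t''}$.
\end{proof}

\subsection{Proof of Theorem~\ref{tfusion}}
The category $\CC$ is graded by $P/Q$. For simple objects $X_i$, the space
$A(\Pi;X_1,X_2,X_3)$ vanishes unless their degrees add up to zero, by
\eqref{disc} and \eqref{arc}. If $\pi_i(X_i)\ne0$, then $X_i$ has degree $\mu_i$.
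This proves the first claim.

Suppose that $\mu_1+\mu_2+\mu_3\in Q$, and let $M=A(\Pi;\pi_1,\pi_2)$, with the
third circle free. By Lemma~\ref{ldress}(i) we can choose $E$ with
$\varepsilon^E\cong\bar\pi_2$. We first construct a surjection of modules
\begin{equation}\label{surj}
M\longrightarrow(\bar\pi_1)^E ,
\end{equation}
following the usual description of the tensor product in a Drinfeld center by a
pair of pants \cite{Ki}.

Take $a\ot\bar v_1\ot\bar v_2$ with $a\in A(\Pi;X_1,X_2,Y)$. Fill the second hole
with the vertex $\bar v_2\in\Hom(\one,E\ot\bar X_2)$, and lay its $E$-strand along
a fixed arc to the third circle. The result is a tube from $\bar X_1$ to
$E\ot Y$, which we apply to $\bar v_1$. By the definitions of $\varepsilon^E$ and
$(\bar\pi_1)^E$, this respects \eqref{rel} and commutes with tubes at the third
circle. To see that it is onto, let $E'$ be a finite dimensional summand of $E$.
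Take $X_2=E'$, $\bar X_1=E'\ot Y$, the cup as $\bar v_2$, and the net $a$
consisting of the two evident strands. This gives the inclusion of
$\bar\pi_1(E'\ot Y)$ in $(\bar\pi_1)^E(Y)$.

Next we separate the series $\mu_3$ from the others. For $\mu\in P$ let $Z_\mu$ be
the image of $t\mapsto(q^\mu t,q^{-\mu}t)$ in $(T_\Cset/W)^2$. It is closed and
irreducible. If $Z_{\mu_3}\subset Z_{\mu}$, then there are $w,w'\in W$ with
$w(q^{\mu_3}t)=q^{2\mu}w'(q^{-\mu_3}t)$ for all $t$. This forces $w=w'$ and
$\mu=w\mu_3$. Fix $Y$ with $Y_{\mu_3}\ne0$. We can then choose a regular function
on $(T_\Cset/W)^2$ which is not identically zero on $Z_{\mu_3}$, but vanishes on
$Z_\mu$ for every weight $\mu\notin W\mu_3$ of $Y$. By \eqref{scalars} it is the
eigenvalue of a polynomial $p\in\TT(Y,Y)$ in the Wilson tubes.

Assume that $\HH(\Pi;\pi_1,\pi_2,\pi_3)=0$ for $t_3$ in a set of positive
measure. All the functions $\Phi_{\pi_3}(\xi,\eta)$ of Section~\ref{sspos} vanish
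on this set. Being analytic, they vanish for all $t_3$. Hence
$\pi(p)\Phi_\pi(\xi,\eta)=0$ for all $\pi\in\Omega$ and $\xi,\eta\in M(Y)$. By
\eqref{spec} and Lemma~\ref{lfree}, $p$ annihilates $M(Y)$.

By \eqref{surj} and Lemma~\ref{ldress}(ii), $p$ then annihilates
$\sig_{\mu_3,t}(Y)$ for all
\[
t=(t_1t_2)^{-1}q^{-2\rho-\nu-\nu'},\qquad
\nu,\nu'\in Q_+,\quad \nu'-\nu=\mu_1+\mu_2+\mu_3 .
\]
Here $\nu$ runs through a translate of $Q_+$, so these points are Zariski dense in
$T_\Cset$. This contradicts the choice of $p$. \qed

\subsection{The case of $SL_2$}

\begin{proposition}
Let $G=SL_2$, and let $\Sig$ be closed of genus $g\ge2$. Then almost all fibers in
Corollary~\ref{cspec} are one dimensional, and $H_\Sig(aa^\vee)>0$ for every
nonzero $a\in\Sk(\Sig)$.
\end{proposition}

\begin{proof}
Let $\omega$ be the fundamental weight and $V=L(\omega)$. When all marked points
have color $V$, the Temperley--Lieb calculus shows that every net is a combination
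of embedded $1$-manifolds of color $V$. Identifying $V$ with $\bar V$ affects only
nonzero scalar factors, which we ignore.

If $\mu_i=n_i\omega$ with $n_i\ge0$, then $\pi_i(V^{\ot n_i})$ is a line, and it
generates $\pi_i$. So $A(\Pi;\pi_1,\pi_2,\pi_3)$ is spanned by $1$-manifolds with
$n_i$ ends on the $i$-th circle. One with an arc parallel to the boundary gives
zero, because $\pi_i(V^{\ot(n_i-2)})=0$. The others differ from the standard
system of arcs only by rotations of the circles and by closed components, and
these act by scalars. So the standard system spans. By Corollary~\ref{cspec}, for
each admissible tuple $n=(n_j)$ the tensor product $\xi_n(t)$ of the standard
systems is nonzero for almost all $t$. This proves the first claim.

The space $\Sk(\Sig)$ is spanned by multicurves without contractible components.
These are classified by their Dehn--Thurston coordinates \cite{PH}: an admissible
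tuple of intersection numbers $n_j$ with the curves $\ga_j$, and twists
$k_j\in\Zset$, with $k_j\ge0$ when $n_j=0$. The section defined by such a
multicurve vanishes unless $\mu_j\le n_j\omega$ for all $j$. At $\mu_j=n_j\omega$
it equals
\[
\prod_{n_j>0}t_j^{k_j\omega}\prod_{n_j=0}(t_j^{\omega}+t_j^{-\omega})^{k_j}
\cdot\xi_n(t).
\]
For fixed $n$ the scalar factors are linearly independent functions of $t$.
Evaluating a linear relation at a maximal $n$ occurring in it shows that the
multicurves are linearly independent in $\HH(\Sig)$.
\end{proof}

\end{document}
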